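\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sy}{\mathbb S^d}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Pu}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\Nn}{\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[A universal rate of stochastic homogenization]{A universal rate of stochastic homogenization for elliptic equations in nondivergence form}
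\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider fully nonlinear, uniformly elliptic equations with a finite range of dependence, assuming neither convexity nor differentiability of the operator. We prove that the homogenization error for the Dirichlet problem exceeds $t$ with probability at most $C\exp(-ct^{4d}\ep^{-d})$. The error is therefore $O(\ep^{1/4})$ in every dimension and for every ellipticity ratio. In the plane, $1/4$ can be replaced by any exponent below $1/3$. The proof combines an estimate for third derivatives along martingales, obtained from a Monge--Amp\`ere equation in phase space, with a concentration argument which improves the rate of the correctors step by step.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and summary of the results}

We study the rate at which the solution of
\begin{equation}\label{e.het}
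F\Big(D^2u^\ep,\frac x\ep\Big)=f\ \text{ in }U,\qquad u^\ep=g\ \text{ on }\partial U,
\end{equation}
converges, as $\ep\to0$, to the solution of the homogenized problem
\begin{equation}\label{e.hom}
\overline F(D^2u)=f\ \text{ in }U,\qquad u=g\ \text{ on }\partial U.
\end{equation}
The operator $F$ is random and uniformly elliptic, with a finite range of dependence. It may be a general Isaacs operator.

Convergence was proved for linear equations by Papanicolaou and Varadhan~\cite{PV} and Yurinski\u\i~\cite{Y}, and in general by Caffarelli, Souganidis and Wang~\cite{CSW}. Caffarelli and Souganidis~\cite{CS} obtained a subalgebraic rate. Armstrong and Smart~\cite{AS} then showed that, for each $p<d$, the error is $O(\ep^\alpha)$ outside an event of probability $C\exp(-\ep^{-p})$, with $\alpha\ge c_0(d-p)$. Their constant $c_0$ is not explicit. It depends on the ellipticity ratio, in particular through the exponents of the $W^{2,\sigma}$ and $W^{3,\sigma}$ estimates, which degenerate as that ratio grows. In \cite[Section 7.2]{AS} they posed the problem of finding the best $\alpha$, and asked whether $\alpha$ can be made to depend only on $d$ and the ellipticity of $\overline F$.

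Optimal or nearly optimal estimates have since been found for linear equations \cite{AL,AFL,GT,GST}; see \cite{HM} for degenerate coefficients. For periodic nonlinear equations, explicit rates are available under convexity or when $u$ is smooth \cite{CM,ST}. These results use second-order regularity of the limit, which fails for nonconvex operators \cite{NV}. For general $F$ we know of no published improvement of the rate in~\cite{AS}.

Here we show that one may take $c_0=1/(4d)$, that is,
\[
\alpha=\frac14\Big(1-\frac pd\Big).
\]
In particular the answer to the question above is yes, and no dependence on the ellipticity remains. We do not claim that $1/4$ is optimal. The deterministic half of our argument reaches every exponent below $1/3$, but the probabilistic half does so only when $\overline F$ has $C^{1,1/2}$ estimates, as it does in the plane.

The following heuristic explains the exponents. Suppose that correctors in balls of microscopic radius $r$ have size $r^{2-\beta}$. Near a point where $|D^2u|\approx M$ and $|D^3u|\approx T$, the best local error is
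\[
\inf_r\,(Mr^{-\beta}+T\ep r)\approx(\ep T)^\theta M^{1-\theta},\qquad \theta:=\frac\beta{1+\beta}.
\]
With respect to Lebesgue measure, only tiny powers of $T$ and $M$ are known to be integrable. However, every translate of $u$ is also a solution, up to the variation of $f$. It is therefore enough to integrate along martingales $X$ for which $Du(X)$ is nearly a martingale too. We prove that $T^{1/2}$ and $M^2$ are almost integrable along such processes. This gives the rate $\ep^\theta$, up to an arbitrarily small loss, provided that $\theta\le1/3$. We then feed this estimate into a concentration argument which increases $\beta$, and iterate until $\theta>1/4$.

Several ideas are borrowed. Bounding occupation measures by solving a Monge--Amp\`ere equation goes back to Aleksandrov and Krylov \cite{K}. The induction which frees the exponent from the dimension is modeled on the broad--narrow analysis of Bourgain and Guth \cite{BG}. We use the perturbed test functions of Evans \cite{Ev} and large-scale regularity in the manner of \cite{AvL,AL}. Concentration over independent layers has been used for Hamilton--Jacobi equations in \cite{AC,DSZ}. The theorem of \cite{AS} is needed to start the iteration.

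\subsection{Hypotheses and known results}

Let $d\ge2$ and $\Lambda>1$. We write $\Sy$ for the symmetric matrices, with the operator norm, and set
\[
\Pu^-(A):=\inf_{I\le a\le\Lambda I}\big(-\tr(aA)\big),\qquad \Pu^+(A):=\sup_{I\le a\le\Lambda I}\big(-\tr(aA)\big).
\]
Equations are understood in the viscosity sense. A \emph{quadratic} is a polynomial of degree at most two.

As in \cite{AS}, $\Omega$ is the set of $F:\Sy\times\R^d\to\R$ such that $F(0,\cdot)$ is bounded,
\[
\Pu^-(A-B)\le F(A,x)-F(B,x)\le\Pu^+(A-B),
\]
and $|F(A,x)-F(A,y)|\le C(1+|A|)|x-y|^{\sigma}$ for some $C$ and $\sigma\in(\frac12,1]$ depending on $F$. The last condition serves only to ensure the comparison principle. The operators independent of $x$ form the subset $\overline\Omega$. Let $\mathcal F(V)$ be the $\sigma$-algebra generated by the values $F(A,x)$ with $x\in V$. We consider probability measures $\P$ on $(\Omega,\mathcal F(\R^d))$ such that:
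\begin{itemize}
\item[(P1)] $|F(0,\cdot)|\le K_0$ almost surely;
\item[(P2)] $\P$ is invariant under translations by $\Z^d$;
\item[(P3)] $\mathcal F(V)$ and $\mathcal F(V')$ are independent whenever $\dist(V,V')\ge1$.
\end{itemize}
Throughout, $U$ is a bounded smooth domain, $f\in C^{0,1}(U)$ and $g\in C^{0,1}(\partial U)$. By \emph{the data} we mean $d$, $\Lambda$, $K_0$, $U$ and the Lipschitz norms of $f$ and $g$.

\begin{theorem}[{\cite[Theorem 1.2]{AS}}]\label{t.AS}
Assume \textup{(P1)--(P3)}. There is $\overline F\in\overline\Omega$, depending only on $\P$ and with $|\overline F(0)|\le K_0$, such that for each $p\in(0,d)$,
\[
\P\Big[\sup_U|u^\ep-u|\ge C\ep^\alpha\Big]\le C\exp(-\ep^{-p})\qquad(0<\ep\le1).
\]
Here $\alpha=\alpha(p,d,\Lambda)>0$, and $C$ depends only on $p$ and the data.
\end{theorem}

We use freely the ABP inequality and the interior and global continuity estimates for the Pucci inequalities \cite[Chapters 3 and 4]{CC}, as well as three other standard facts.
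\begin{itemize}
\item[(F1)] If $F(D^2u,\cdot)\le f_1$ and $F(D^2v,\cdot)\ge f_2$, with $f_1,f_2$ continuous, then $\Pu^-(D^2(u-v))\le f_1-f_2$.
\item[(F2)] If $|w|\le1$ in $B_1$, and either $\Pu^+(D^2w)\ge t$ or $\Pu^-(D^2w)\le-t$ there, then $t\le C(d,\Lambda)$.
\item[(F3)] There is $\nu_0(d,\Lambda)\in(0,\frac12]$ such that, if $G\in\overline\Omega$ and $G(D^2u)=f$ in $B_1$, then $\|u\|_{C^{1,\nu_0}(B_{3/4})}\le C(\|u\|_{L^\infty}+\|f-G(0)\|_{L^\infty})$; see \cite[Chapters 5 and 8]{CC}.
\end{itemize}

\subsection{Statement of the main results}

\begin{theorem}\label{t.main}
Assume \textup{(P1)--(P3)}. There is $C$, depending only on the data, such that for all $\ep\in(0,1]$ and $t>0$,
\[
\P\Big[\sup_U|u^\ep-u|\ge t\Big]\le C\exp\big(-t^{4d}\ep^{-d}/C\big).
\]
In particular, $\mathbb E[\sup_U|u^\ep-u|]\le C\ep^{1/4}$, and Theorem~\ref{t.AS} holds with $\alpha=\frac14(1-\frac pd)$.
\end{theorem}

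We say that $G\in\overline\Omega$ \emph{has $C^{1,\nu}$ estimates} with constant $C_\nu$ if, for every $A\in\Sy$, every solution of $G(A+D^2w)=G(A)$ in $B_1$ satisfies $\|w\|_{C^{1,\nu}(B_{1/2})}\le C_\nu\|w\|_{L^\infty(B_1)}$.

\begin{theorem}\label{t.nu}
Assume \textup{(P1)--(P3)} and that $\overline F$ has $C^{1,\nu}$ estimates for some $\nu\in(0,\frac12]$. Let $0<\alpha<1/(4-2\nu)$. There is $C$, depending only on the data, $\nu$, $C_\nu$ and $\alpha$, such that for all $\ep\in(0,1]$ and $t>0$,
\[
\P\Big[\sup_U|u^\ep-u|\ge t\Big]\le C\exp\big(-t^{d/\alpha}\ep^{-d}/C\big).
\]
\end{theorem}

By (F3) we can always take $\nu=\nu_0$, so Theorem~\ref{t.main} is a special case. If $d=2$, Nirenberg's estimate \cite[Chapter 4]{FR} allows $\nu=\frac12$, and hence every $\alpha<\frac13$.

\subsection{Outline of the paper}

Section~\ref{s.mart} contains the estimate along martingales. In Section~\ref{s.det} we use it to pass deterministically from correctors to the Dirichlet problem. The correctors are estimated in Section~\ref{s.corr}, and Theorem~\ref{t.nu} is proved in Section~\ref{s.proof}. Section~\ref{s.rem} discusses what remains open. The constants $C,c>0$ depend on $d$, $\Lambda$ and the fixed parameters of the statement being proved.

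\section{Regularity along martingales}\label{s.mart}

In this section $G\in\overline\Omega$ and
\begin{equation}\label{e.norm}
G(D^2u)=f\ \text{ in }B_1,\qquad |Du|\le1,\qquad \Lip f\le1.
\end{equation}

\subsection{The main estimate}

For $B_s(x)\subseteq B_1$ we define
\begin{gather*}
\K(x,s):=s+\frac1s\inf_{Q\text{ quadratic}}\|Du-DQ\|_{L^\infty(B_s(x))},\qquad \T(x,s):=\frac{\K(x,s)}s,\\
\M(x,s):=1+\frac1s\inf_{p\in\R^d}\|Du-p\|_{L^\infty(B_s(x))}.
\end{gather*}
Thus $\T$ and $\M$ are versions of $1+|D^3u|$ and $1+|D^2u|$ at scale $s$. We have $\K\le\M$, and a minimizing $Q$ satisfies $|D^2Q|\le C\M$. If $B_s(x)\subseteq B_{s'}(x')$, then
\begin{equation}\label{e.mono}
\K(x,s)\le\frac{s'}s\K(x',s'),\qquad \M(x,s)\le\frac{s'}s\M(x',s').
\end{equation}
By (F2), $|f-G(D^2Q)|\le C\K(x,s)$ in $B_s(x)$. Hence (F3) gives
\begin{equation}\label{e.hold}
\begin{aligned}
[Du-DQ]_{C^{\nu_0}(B_{3s/4}(x))}&\le C\K(x,s)s^{1-\nu_0},\\
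[Du]_{C^{\nu_0}(B_{3s/4}(x))}&\le C\M(x,s)s^{1-\nu_0}.
\end{aligned}
\end{equation}

\begin{definition}
A \emph{$b$-step from $x$} is a probability measure $\mu$ on $\overline B_b(x)\setminus B_{b/2}(x)$ with barycenter $x$, whose covariance matrix has condition number at most $\Lambda$. It is \emph{admissible} if
\[
\Big|\int Du\,d\mu-Du(x)\Big|\le b^2.
\]
An \emph{admissible chain} is a Markov chain $(X_n)$ with a Borel transition kernel $\mu_x$ which is an admissible $b$-step from $x$ for each $x\in B_{1/2}$. Unless stated otherwise, $X_0=0$. We write $\E$ for its expectation and $\tau_r$ for its exit time from $B_r$.
\end{definition}

\begin{proposition}\label{p.mart}
For each $\kappa>0$ there is $C(\kappa,d,\Lambda)$ such that, for every admissible chain and $b\le s\le\frac1{100}$,
\[
\E\sum_{n<\tau_{1/4}}b^2\Big(\T(X_n,s)^{1/2}+\M(X_n,s)^2\Big)\le Cs^{-\kappa}.
\]
\end{proposition}

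\subsection{Preliminaries}

By optional stopping, if $b\le s$, the time $\tau$ needed to leave $B_s(x)$ from $x$ satisfies $s^2\le b^2\E\tau\le16s^2$. The next lemma says that the chain detects the oscillation of a function.

\begin{lemma}\label{l.spread}
For $\omega,C_0>0$ there is $c>0$ with the following property. Let $B_{5s}(x)\subseteq B_{1/2}$ and $b\le cs$, and let $w\in C(B_{5s}(x))$ satisfy $\osc_{B_s(x)}w\ge\omega$,
\begin{align*}
|w(y)-w(y')|&\le C_0(|y-y'|/s)^{\nu_0}+c&&\text{for }y,y'\in B_{2s}(x),\\
\Big|\int w\,d\mu_y-w(y)\Big|&\le c\,b^2/s^2&&\text{for }y\in B_{4s}(x).
\end{align*}
If $X_0=x$ and $\tau$ is the exit time from $B_{4s}(x)$, then $w(X_\tau)$ has variance at least $c$.
\end{lemma}

\begin{proof}
For small $c$, there are $y\in B_s(x)$ and $\delta(\omega,C_0)>0$ such that $|w-w(x)|\ge\omega/6$ on $B_{\delta s}(y)$. Let $\tau'\le\tau$ be the exit time from $B_{2s}(y)\setminus B_{\delta s}(y)$. If $m(d,\Lambda)$ is large and $b/(\delta s)$ is small, Taylor's formula shows that $|X_n-y|^{-m}$ is a submartingale up to time $\tau'$. So $X_{\tau'}\in B_{\delta s}(y)$ with probability at least some $p(\delta)>0$.

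The process $w(X_n)$ differs from a martingale by a process whose total variation up to time $\tau$ has mean at most $Cc$. Hence $\E|w(X_\tau)-w(x)|\ge p\omega/6-Cc$, while $|\E w(X_\tau)-w(x)|\le Cc$. The claim follows.
\end{proof}

We measure how far $u$ is from depending on only $k$ variables, modulo quadratics, by
\[
\Nn_k(x,s):=\frac1s\inf_{V,\ell}\|\pi_{V^\perp}Du-\ell\|_{L^\infty(B_s(x))}.
\]
Here $V$ ranges over $k$-dimensional subspaces, $\ell$ ranges over affine maps, and $\pi_{V^\perp}$ is the orthogonal projection. Note that $\Nn_d=0$.

\begin{lemma}\label{l.graph}
For each $\delta>0$ there is $\rho>0$ with the following property. If $\Nn_k(0,1)\le\rho$, there are a $k$-dimensional subspace $V$, a quadratic $Q$ and a continuous map $\Pi:V\to V$ with $|\Pi|\le C(d)$ such that, with $\pi:=\pi_V$,
\begin{equation}\label{e.graph}
|Du-DQ-\Pi\circ\pi|\le\delta\quad\text{in }B_{1/2}.
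\end{equation}
\end{lemma}

\begin{proof}
Otherwise, take counterexamples with $\rho\to0$. By \eqref{e.hold}, after subtracting constants, a subsequence converges in $C^1(B_{3/4})$. The limit $u$ has $|Du|\le1$, and $\pi_{V^\perp}Du$ is affine for some $V$. All second derivatives of $u$ which involve a direction in $V^\perp$ are then constant. Thus $u=Q+\varphi\circ\pi$ with $|DQ|\le C$. So \eqref{e.graph} holds far along the subsequence, with $\Pi$ an extension of $D\varphi|_{V\cap\overline B_{1/2}}$. This is a contradiction.
\end{proof}

We will cut the path into segments as follows. Let $4b\le s\le\frac1{200}$ and $r+4s\le\frac13$. Suppose that each point has been declared \emph{broad} or \emph{narrow}, in a Borel way. Put $n_0:=0$ and $x_j:=X_{n_j}$. Let $n_{j+1}$ be the first time after $n_j$ at which the chain is outside $B_{s/4}(x_j)$ if $x_j$ is narrow, or outside $B_{4s}(x_j)$ if $x_j$ is broad. Let $J$ be the first index with $n_J\ge\tau_r$, and let $\E_j$ denote the conditional expectation at time $n_j$. Then
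\begin{equation}\label{e.seg}
n_J\le\tau_{r+4s},\qquad cs^2\le b^2\,\E_j[n_{j+1}-n_j]\le Cs^2,\qquad s^2\E J\le C.
\end{equation}

\subsection{An estimate in phase space}

The idea of the next lemma is that, at broad points, the process $(\pi X,\pi Du(X))$ spreads in $2k$ directions, although it is confined near a $k$-dimensional graph. Such points therefore cannot be visited often.

\begin{lemma}\label{l.broad}
Let $1\le k\le d$ and $\rho\in(0,1)$. Declare $x$ broad if $\Nn_{k-1}(x,s)>\rho\K(x,8s)$. There are $C,c$, depending on $(d,\Lambda,\rho)$, such that if $b\le cs$ and \eqref{e.graph} holds with $\dim V=k$ and $\delta\le cs^2$, then
\[
\E\sum_{j<J,\ x_j\text{ broad}}s^2\,\T(x_j,8s)^{1/2}\le C|\log s|.
\]
\end{lemma}

\begin{proof}
Subtracting a quadratic changes neither $\K$, nor $\Nn_{k-1}$, nor admissibility. So we may take $Q=0$ in \eqref{e.graph}.

\emph{Step 1.} We introduce a convex function. The points $Y_n:=(\pi X_n,\pi Du(X_n))$ lie in a ball $\mathcal B\subseteq V\times V$ of radius $C$. By Aleksandrov's theorem \cite[Chapter 1]{Gu}, there is a convex function $H$ on $2\mathcal B$, vanishing on the boundary, whose Monge--Amp\`ere measure is given by
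\[
\det D^2H(y,p)=\big(|p-\Pi(y)|+s^2\big)^{-k}.
\]
The total mass is at most $C|\log s|$. By Aleksandrov's maximum principle, so are $|H|$ and the Lipschitz constant of $H$ on $\mathcal B$. Put
\[
\Delta_j:=\E_jH(Y_{n_{j+1}})-H(\E_jY_{n_{j+1}})\ge0.
\]
Admissibility gives $|\E_jY_{n_{j+1}}-Y_{n_j}|\le Cs^2$. Telescoping and using \eqref{e.seg}, we get $\E\sum_{j<J}\Delta_j\le C|\log s|$.

Fix a large $T_0(\rho)$. The indices with $\T(x_j,8s)\le T_0$ contribute at most $C$ to the sum in the lemma. It therefore suffices to prove that
\begin{equation}\label{e.gain}
\Delta_j\ge cs^2\T(x,8s)^{1/2}\quad\text{if $x:=x_j$ is broad and }\T(x,8s)\ge T_0.
\end{equation}

\emph{Step 2.} We show that $Y_{n_{j+1}}$ is nondegenerate in suitable coordinates. Write $K:=\K(x,8s)\ge8s$, and let $Q$ be the minimizing quadratic in $B_{8s}(x)$. Define an affine map of $V\times V$ by
\[
\Xi(y,p):=\Big(\frac{y-\pi x}s,\ \frac{p-\pi DQ(y+\pi_{V^\perp}x)}{Ks}\Big),
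\]
and set $W(y):=\Xi(\pi y,\pi Du(y))$ for $y\in B_{8s}(x)$. The point $y':=\pi y+\pi_{V^\perp}x$ also lies in $B_{8s}(x)$. By \eqref{e.graph}, the second component of $W(y)$ is within $2\delta/(Ks)$ of $\pi(Du-DQ)(y')/(Ks)$. So this component is bounded by $9$, and by \eqref{e.hold} the function $W$ satisfies the continuity hypothesis of Lemma~\ref{l.spread}. The drift of $W(X_n)$ in one step is at most $b^2/(Ks)\le b^2/(T_0s^2)$.

Let $\xi=(q,z)\in V\times V$ be a unit vector and $\omega:=\osc_{B_s(x)}\xi\cdot W$. If $|z|\le\frac1{20}$, then $\omega\ge2|q|-18|z|\ge1$. Otherwise, $z\cdot Du/|z|$ is within $20\omega Ks$ of an affine function on $B_s(x)$. Using the subspace $V\cap z^\perp$, we find
\[
\rho K<\Nn_{k-1}(x,s)\le20\omega K+\delta/s,
\]
so that $\omega\ge\rho/40$. By Lemma~\ref{l.spread}, the bounded random vector $W_*:=\Xi(Y_{n_{j+1}})$ has conditional covariance $\Sigma\ge cI$.

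\emph{Step 3.} We prove \eqref{e.gain}. Let $m:=\E_jW_*$. Let $\widetilde H\ge0$ be $H\circ\Xi^{-1}$ minus a supporting affine function at $m$, so that $\E_j\widetilde H(W_*)=\Delta_j$. If $c_1$ is small and $|w|\le c_1$, the weight $1+w\cdot\Sigma^{-1}(W_*-m)$ takes values in $[0,2]$ and has mean one. Under this weight $W_*$ has mean $m+w$. Hence $m+w$ lies in the convex hull of the support of $W_*$, and $\widetilde H(m+w)\le2\Delta_j$ by Jensen's inequality. The Monge--Amp\`ere measure of $\widetilde H$ therefore gives mass at most $C\Delta_j^{2k}$ to $B_{c_1/2}(m)$.

On the other hand, the convex hull property and \eqref{e.graph} give $|p-\Pi(y)|+s^2\le CKs$ on $\Xi^{-1}(B_{c_1/2}(m))$. The Jacobian of $\Xi^{-1}$ is $(Ks^2)^k$. So the same mass is at least $c(Ks^2)^{2k}(Ks)^{-k}$. We conclude that $\Delta_j\ge cK^{1/2}s^{3/2}$, which is \eqref{e.gain}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.mart}]
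\emph{Step 1.} We estimate $I_2(s,r):=\E\sum_{n<\tau_r}b^2\M(X_n,s)^2$. This is a martingale form of Bernstein's argument. Declare $x$ broad if $\M(x,s)>\frac18\M(x,8s)$. On a narrow segment, \eqref{e.mono} gives
\[
\M(X_n,s/2)\le\tfrac14\M(x_j,8s)\le\tfrac12\M(X_n,16s).
\]
On a broad segment, $\M(X_n,s/2)\le16M_j$, where $M_j:=\M(x_j,8s)$. If $M_j$ exceeds a large constant and $b\le cs$, then by \eqref{e.hold} some component of $Du/(M_js)$ satisfies the hypotheses of Lemma~\ref{l.spread}. In that case $Du(x_{j+1})$ has conditional variance at least $cM_j^2s^2$. Telescoping $|Du|^2$, as we telescoped $H$ above, shows that the expected sum of these variances is at most $C$. Hence
\[
I_2(s/2,r)\le\tfrac14I_2(16s,r+4s)+C\qquad\text{if }b\le cs.
\]
We iterate this along the scales $32^{-i}/200$, and use \eqref{e.mono} for intermediate scales and for scales comparable to $b$. This gives $I_2(s,\frac14)\le C$.

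\emph{Step 2.} Let $I(s,r):=\E\sum_{n<\tau_r}b^2\T(X_n,s)^{1/2}$. We prove the following statement by induction on $k$. The case $k=d$ completes the proof.

\smallskip
$(S_k)$ \emph{For each $\kappa>0$ there is $C_\kappa$, and for each $s\le\frac1{100}$ there is $\rho(k,\kappa,s)>0$, such that $\Nn_k(0,1)\le\rho$ and $b\le s$ imply $I(s,\frac14)\le C_\kappa s^{-\kappa}$.}
\smallskip

For $k=0$, Lemma~\ref{l.graph} with $\delta=s^2$ gives $\T(\cdot,s)\le2$ in $B_{1/4}$, and $(S_0)$ follows.

Assume $(S_{k-1})$ and fix $\kappa$. Let $C'$ be its constant for the exponent $\kappa/2$. Let $\sigma\le\frac1{100}$ be chosen below, and set $\rho_1:=\rho(k-1,\kappa/2,\sigma)$. Define broad points as in Lemma~\ref{l.broad}, with $\rho=\rho_1$. Consider a scale $s$ at which the hypotheses of that lemma hold and $b\le\sigma s$.

Suppose that $x_j$ is narrow. Let $Q$ be the minimizing quadratic in $B_{8s}(x_j)$. The function
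\[
y\mapsto\frac{(u-Q)(x_j+sy)}{8s^2\K(x_j,8s)}
\]
satisfies \eqref{e.norm} for another operator in $\overline\Omega$, and it has $\Nn_{k-1}(0,1)\le\rho_1$. The rescaled chain is admissible for it. By $(S_{k-1})$, \eqref{e.mono} and \eqref{e.seg},
\begin{align*}
\E_j\sum_{n_j\le n<n_{j+1}}b^2\T(X_n,\sigma s)^{1/2}&\le8C'\sigma^{-\kappa/2}s^2\T(x_j,8s)^{1/2}\\
&\le CC'\sigma^{-\kappa/2}\,\E_j\sum_{n_j\le n<n_{j+1}}b^2\T(X_n,16s)^{1/2},
\end{align*}
with $C=C(d,\Lambda)$. We fix $\sigma$ so small that $CC'\le\sigma^{-\kappa/2}$.

If $x_j$ is broad, then by \eqref{e.mono} the left side above is at most $C\sigma^{-1}s^2\T(x_j,8s)^{1/2}$. Summing over $j<J$ and using Lemma~\ref{l.broad}, we obtain
\begin{equation}\label{e.rec}
I(\sigma s,r)\le\sigma^{-\kappa}I(16s,r+4s)+C(\kappa)|\log s|.
\end{equation}

Let $s_i:=(\sigma/16)^i/200$. Then $\sigma s_i=16s_{i+1}$ and $\frac14+4\sum_is_i<\frac13$. Iterating \eqref{e.rec} gives
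\[
I(16s_i,\tfrac14)\le C(\kappa)\sigma^{-\kappa i}\le C(\kappa)s_i^{-\kappa},
\]
as long as $b\le c(\kappa)s_i$ and \eqref{e.graph} holds with $\delta\le c(\kappa)s_i^2$. Given the scale $s\ge b$ in $(S_k)$, Lemma~\ref{l.graph} provides $\rho$ such that both conditions hold for all $s_i\ge C(\kappa)s$. Now \eqref{e.mono} yields $(S_k)$.
\end{proof}

\section{From correctors to the Dirichlet problem}\label{s.det}

This section is deterministic. We fix $F\in\Omega$, $G\in\overline\Omega$, $N\ge2$ and $\beta\in(0,\frac12)$. We put
\[
\theta:=\frac\beta{1+\beta}<\frac13,\qquad\text{so that}\qquad \beta(1-\theta)=\theta.
\]
The \emph{corrector} for $A\in\Sy$ in a ball is the solution of $F(A+D^2\phi,\cdot)=G(A)$ in that ball with zero boundary values. We assume the following hypothesis throughout the section.

\smallskip
$\mathrm H(\beta,N)$: \emph{If $B_r(x)\subseteq B_N$, $r\ge1$ and $|A|\le N^3$, then the corrector for $A$ in $B_r(x)$ satisfies $|\phi|\le(1+|A|)r^{2-\beta}$.}
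\smallskip

The hypothesis is preserved when $F$ and $G$ are replaced by $-F(-\,\cdot,\cdot)$ and $-G(-\,\cdot)$. It is therefore enough to prove one-sided estimates.

A quadratic $Q$ and numbers $K,M$ are \emph{compatible at scale $r$} if
\[
1+|D^2Q|\le M,\qquad Mr^{-\beta}\le K\le M\le N^3r^{-2}.
\]
We then put $\eta:=Mr^{-\beta}/K$. Note that $r\ge1$ and $r^{-\beta}\le\eta\le1$.

\subsection{Two lemmas}

We begin with a qualitative approximation.

\begin{lemma}\label{l.qual}
There is a bounded nondecreasing function $\omega$ with $\omega(0+)=0$, depending only on $(d,\Lambda,\beta)$, with the following property. Let $B_{2r}(x)\subseteq B_N$, let $Q,K,M$ be compatible at scale $r$, and let $r\Lip f\le K$ in $B_{2r}(x)$. Suppose that $G(D^2u)=f=F(D^2v,\cdot)$ in $B_r(x)$ and $u=v$ on $\partial B_r(x)$. Suppose also that one of $u,v$ extends to a solution of its equation in $B_{2r}(x)$ which lies within $Kr^2$ of $Q$. Then $|u-v|\le\omega(\eta)Kr^2$ in $B_r(x)$.
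\end{lemma}

\begin{proof}
Let $A:=D^2Q$, and let $\phi$ be the corrector for $A$ in $B_{2r}(x)$. Let $\tilde u,\tilde v,\tilde\phi$ be obtained from $u-Q$, $v-Q$, $\phi$ by the rescaling $w\mapsto w(x+r\,\cdot)/(Kr^2)$. Then $|\tilde\phi|\le4\eta$. By (F1), both $\tilde u$ and $\tilde v-\tilde\phi$ satisfy the two Pucci inequalities with right side $\tilde f:=(f(x+r\,\cdot)-G(A))/K$. By (F2), $|\tilde f|\le C$. So $\tilde u$ and $\tilde v$ are bounded.

Consider a sequence of such configurations with $\eta\to0$; then $r\to\infty$. The interior H\"older estimate for the function which extends shows that the boundary values on $\partial B_1$ converge uniformly along a subsequence. By the global continuity estimate, we may assume that $\tilde u\to u_\infty$ and $\tilde v\to v_\infty$ uniformly on $\overline B_1$. We may also assume that $\tilde f\to f_\infty$ and that $K^{-1}(G(A+K\,\cdot)-G(A))\to G_\infty$ locally uniformly. Then $G_\infty(D^2u_\infty)=f_\infty$.

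The function $v_\infty$ solves the same equation. Indeed, suppose that a quadratic with Hessian $B$ touches it strictly from below at $y$, and that $G_\infty(B)<f_\infty(y)$. Add to this quadratic the rescaled corrector for $A+KB$ in a small fixed ball around $y$. Eventually $|A+KB|\le Mr^2\le N^3$, so this corrector is $O(\eta)$. The sum is a subsolution of the equation for $\tilde v$, which contradicts the comparison principle. Touching from above is treated in the same way. By uniqueness, $u_\infty=v_\infty$.
\end{proof}

The second lemma produces the steps of an admissible chain.

\begin{lemma}\label{l.step}
Let $\psi$ and $P$ be continuous on $\overline B_b(y)$, with values in $\R$ and $\R^d$. Let $a\in\R$, $Z>0$ and $\mathbb A:=\overline B_b(y)\setminus B_{b/2}(y)$. Suppose that, for all $|z|\le Z$ and all quadratics $\varphi$ with $\Pu^-(D^2\varphi)\ge0$,
\begin{equation}\label{e.mp}
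(\psi+z\cdot P-\varphi)(y)\le\max_{\mathbb A}(\psi+z\cdot P-\varphi)+\big(a+\tfrac12|z|\big)b^2.
\end{equation}
Then there is a $b$-step $\mu$ from $y$ such that
\begin{equation}\label{e.dual}
\psi(y)+Z\Big(\Big|\int P\,d\mu-P(y)\Big|-\frac{b^2}2\Big)_+\le\int\psi\,d\mu+ab^2.
\end{equation}
\end{lemma}

\begin{proof}
The pairs $(z,\varphi)$ form a convex set, and the probability measures on $\mathbb A$ form a compact convex set. By the minimax theorem, there is a single $\mu$ such that \eqref{e.mp} holds for all $(z,\varphi)$ with the maximum replaced by the integral against $\mu$. Taking $\varphi=0$ and optimizing in $z$ gives \eqref{e.dual}.

Since the $\varphi$ form a cone, $\int\varphi\,d\mu\le\varphi(y)$ for each of them. Affine $\varphi$ show that the barycenter is $y$. The Hessians $e'\otimes e'-\Lambda e\otimes e$, with $e,e'$ orthonormal, show that the condition number of the covariance is at most $\Lambda$.
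\end{proof}

\subsection{The interior estimate}

We define the \emph{defect} $e(u,f;x,r)$ as the supremum of $0$ and of all $t$ for which there is $v\in C(\overline B_r(x))$ with
\begin{equation}\label{e.comp}
F(D^2v,\cdot)\ge f+t\ \text{ in }B_r(x),\qquad v\ge u,\qquad v(x)=u(x).
\end{equation}
If $F(D^2v_0,\cdot)=f$ in $B_r(x)$ and $v_0=u$ on the boundary, then comparison gives $v(x)\ge v_0(x)+tr^2/(2d\Lambda)$ for $t\ge0$. Hence
\begin{equation}\label{e.ev}
e(u,f;x,r)\le2d\Lambda r^{-2}\|u-v_0\|_{L^\infty(B_r(x))}.
\end{equation}

\begin{proposition}\label{p.int}
For each $\kappa>0$ there is $C_0(\kappa,\beta,d,\Lambda)$ with the following property. Let $B_{2r}(x)\subseteq B_N$, and let $Q,K,M$ be compatible at scale $r$. If $G(D^2u)=f$, $r\Lip f\le K$ and $|u-Q|\le Kr^2$ in $B_{2r}(x)$, then
\[
e(u,f;x,r)\le C_0r^{\kappa}K^\theta M^{1-\theta}r^{-\theta}.
\]
\end{proposition}

\begin{proof}
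The claim is that $e\le\lambda K$, where $\lambda:=C_0r^\kappa\eta^{1-\theta}$. We will choose, in this order, $R$ large, $Z$ large, $\lambda_0$ small and $C_0\ge1$ large. The constants $C,c$ do not depend on these.

\emph{Step 1.} We dispose of the case $\lambda\ge\lambda_0$. By \eqref{e.ev} and Lemma~\ref{l.qual}, $e\le2d\Lambda\omega(\eta)K$. Choose $\eta_0$ with $2d\Lambda\omega(\eta_0)\le\lambda_0$, and then $C_0$ with $C_0\eta_0\ge2d\Lambda\sup\omega$. The claim follows both when $\eta\le\eta_0$ and when $\eta>\eta_0$.

Since $\lambda\ge\eta\ge r^{-\beta}$, this covers all $r\le\lambda_0^{-1/\beta}$. By induction we may assume that the proposition holds for radii at most $r/2$, and that $\lambda<\lambda_0$.

\emph{Step 2.} We rescale and apply the induction hypothesis. With $A:=D^2Q$, put
\[
\tilde u(y):=\frac{(u-Q)(x+ry)}{C_1Kr^2},\qquad \tilde f(y):=\frac{f(x+ry)-G(A)}{C_1K},
\]
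and $\tilde F(B,y):=(F(A+C_1KB,x+ry)-G(A))/(C_1K)$. By (F2) and (F3), we can fix $C_1(d,\Lambda)\ge2$ so that $\|\tilde u\|_{C^{1,\nu_0}(B_{3/2})}\le1$. Then $\tilde u$ satisfies \eqref{e.norm}, with $\Lip\tilde f\le\frac12$. Let $\K,\T,\M$ refer to $\tilde u$, and let $\tilde e$ denote defects for $\tilde F$; these are the original defects divided by $C_1K$. Set $b:=1/R$.

Write $\tilde u_\zeta:=\tilde u(\cdot+\zeta)$ and $\tilde f_\zeta:=\tilde f(\cdot+\zeta)$. We claim that, for $y\in B_{1/2}$, $y'\in B_{b/2}(y)$ and $|\zeta|\le b$,
\begin{equation}\label{e.sub}
\tilde e(\tilde u_\zeta,\tilde f_\zeta;y',b/2)\le\lambda\Theta(y),\qquad \Theta(y):=C_2R^{-\kappa}\big(\T(y,4b)^{1/2}+\M(y,4b)^2\big),
\end{equation}
for a constant $C_2\ge1$ independent of $R$, $Z$, $\lambda_0$ and $C_0$.

In the original variables, the translate of $u$ satisfies the hypotheses of the proposition, for a suitable quadratic, with
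\[
r':=rb/2,\qquad K':=CK\K(y,4b),\qquad M':=CM\M(y,4b).
\]
To check compatibility, note that $4b\le\K\le\M\le CR$. So $K'\le M'$, and $M'r'^2\le Mr^2$ when $R$ is large. Also $M'r'^{-\beta}/K'\le CR^3\eta\le1$ when $\lambda_0$ is small. The induction hypothesis now bounds the left side of \eqref{e.sub} by $C\lambda R^{-\kappa}\T^\theta\M^{1-\theta}$. Since $\theta\le\frac13$, we have $2\theta+\frac12(1-\theta)\le1$. As $\T,\M\ge1$, it follows that $\T^\theta\M^{1-\theta}\le\T^{1/2}+\M^2$. This proves \eqref{e.sub}.

\emph{Step 3.} We derive a maximum principle. Let $t\ge0$ and $v\in C(\overline B_1)$ satisfy $\tilde F(D^2v,\cdot)\ge\tilde f+t$, $v\ge\tilde u$ and $v(0)=\tilde u(0)$. We must show that $t\le\lambda/C_1$. Put $\psi:=(\tilde u-v)/\lambda\le0$.

Fix $y\in B_{1/2}$, $|z|\le Z$ and a quadratic $\varphi$ with $\Pu^-(D^2\varphi)\ge0$. Let $\zeta:=\lambda z$, so that $|\zeta|\le b$ for small $\lambda_0$. Define
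\[
w:=v+\lambda\varphi-\Big(\lambda\Theta(y)+\frac{|\zeta|}2-\frac t{2d\Lambda}\Big)|\cdot-y|^2.
\]
By ellipticity, $\tilde F(D^2w,\cdot)\ge\tilde f_\zeta+2d\lambda\Theta(y)$. By \eqref{e.sub}, the maximum of $\tilde u_\zeta-w$ over $\overline B_b(y)$ cannot be attained in $B_{b/2}(y)$. So it is attained in the annulus $\mathbb A$ of Lemma~\ref{l.step}. Moreover, for small $\lambda_0$,
\[
|\tilde u_\zeta-\tilde u-\zeta\cdot D\tilde u|\le(\lambda Z)^{1+\nu_0}\le\tfrac12\lambda\Theta(y)b^2\quad\text{in }B_1.
\]
Dividing by $\lambda$, we obtain \eqref{e.mp} with
\[
P=D\tilde u,\qquad a=2\Theta(y)-\frac t{8d\Lambda\lambda}.
\]

\emph{Step 4.} We construct an admissible chain and conclude. Let $\mathcal O:=\{y\in B_{1/2}:\psi(y)>-1\}$. Since $\psi\le0$ and $\Theta\le C(R)$, we can choose $Z(R)$ so large that, for $y\in\mathcal O$, \eqref{e.dual} forces the step to be admissible. So for each $y\in\mathcal O$ there is an admissible step $\mu_y$ with
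\begin{equation}\label{e.sm}
\psi(y)\le\int\psi\,d\mu_y+\big(2\Theta(y)-ct/\lambda\big)b^2.
\end{equation}
Admissible steps also exist at the other points of $B_{1/2}$. Indeed, (F1) applied to difference quotients gives $\Pu^-(D^2(z\cdot D\tilde u))\le|z|/2$, so Lemma~\ref{l.step} applies with $\psi=0$ and $a=0$. These conditions are closed in $(y,\mu_y)$, so the Kuratowski--Ryll-Nardzewski theorem lets us choose $y\mapsto\mu_y$ Borel.

Let $\tau\le\tau_{1/4}$ be the exit time of the chain from $\mathcal O\cap B_{1/4}$. We sum \eqref{e.sm}, and apply Proposition~\ref{p.mart} with exponent $\kappa/2$ and $s=4b$. Since $\psi(0)=0$, we get
\[
-\E\psi(X_\tau)+\frac{ct}\lambda b^2\,\E\tau\le2\E\sum_{n<\tau_{1/4}}b^2\Theta(X_n)\le CR^{-\kappa/2}.
\]
For large $R$, it follows that $\psi(X_\tau)>-1$ with probability at least $\frac12$. On this event $|X_\tau|\ge\frac14$. Hence $b^2\E\tau\ge\E|X_\tau|^2\ge\frac1{32}$, and so $t\le CR^{-\kappa/2}\lambda\le\lambda/C_1$ for large $R$.
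\end{proof}

\subsection{The Dirichlet problem and large-scale regularity}

\begin{proposition}\label{p.dir}
Let $U\subseteq B_1$ be a smooth domain and $\kappa>0$. There is $C(U,\kappa,\beta,d,\Lambda)$ with the following property. Let $N\ge C$, $B_r(x)\subseteq B_N$ and $r^{-\beta}\le K\le1$. Suppose that $G(D^2u)=f=F(D^2v,\cdot)$ in $U_r:=x+rU$ and $u=v=\ell+g$ on $\partial U_r$, where $\ell$ is affine and
\[
\Lip g\le Kr,\qquad \|f-G(0)\|_{L^\infty}+r\Lip f\le K.
\]
Then $|u-v|\le Cr^\kappa(K/r)^\theta r^2$ in $U_r$.
\end{proposition}

\begin{proof}
We may take $\ell=0$. Set $E:=r^\kappa(K/r)^\theta\ge r^{-\beta}$ and $D(y):=\dist(y,\partial U_r)/r$.

\emph{Step 1.} We estimate the solutions near the boundary. At each $y_0\in\partial U$, the exterior ball condition provides a barrier $w$ with $\Pu^-(D^2w)\ge1$ and $c|y-y_0|^2\le w(y)\le C|y-y_0|$ in $U$. After rescaling, we compare with multiples of $\delta+w/\delta$ and optimize in $\delta\in(0,1]$. This gives, for $y_0\in\partial U_r$ and $y\in U_r$,
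\begin{equation}\label{e.bdry}
|u(y)-g(y_0)|\le CKr^2(|y-y_0|/r)^{1/2}.
\end{equation}
The same argument applies to $v-\phi$, where $\phi$ is the corrector for $A=0$ in $B_r(x)$. So $v$ satisfies \eqref{e.bdry} with an additional error $2r^{2-\beta}$. In the layer $\{rD\le2\}$ we thus have $|u-v|\le Cr^{2-\beta}\le CEr^2$.

\emph{Step 2.} We bound the defect at a point $y$ with $r':=rD/2\ge1$, where $D=D(y)$. By \eqref{e.bdry}, Proposition~\ref{p.int} applies in $B_{2r'}(y)$ with $Q$ constant and
\[
M':=CD^{-3/2},\qquad K':=\max\{CKD^{-3/2},M'r'^{-\beta}\}\le CKD^{-3/2-\beta}.
\]
Since $\theta(1+\beta)=\beta$, it gives $e(u,f;y,r')\le CED^{-3/2-\beta}$.

\emph{Step 3.} We conclude with a barrier. There is $\Psi\in C^2(U_r)\cap C(\overline U_r)$ with
\[
0\le\Psi\le Cr^2,\qquad \Pu^-(D^2\Psi)\ge D^{-3/2-\beta}.
\]
In the variables of $U$, take $C\varrho^{1/2-\beta}+C'(1-|y|^2)$, where $\varrho$ is smooth, positive in $U$, and equal to the distance to $\partial U$ near the boundary.

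Let $y$ maximize $u-v-C''E\Psi$ over $\overline U_r$. If $rD(y)\ge2$, then $v+C''E\Psi$ plus a constant satisfies \eqref{e.comp} in $B_{r'}(y)$ with $t=cC''ED(y)^{-3/2-\beta}$. For large $C''$ this contradicts Step 2. So $y$ lies in the layer of Step 1, and $u-v\le CEr^2$. The opposite bound follows by symmetry.
\end{proof}

\begin{lemma}\label{l.reg}
Suppose that $G$ has $C^{1,\nu}$ estimates, and that $0<\nu'<\nu\le\frac12$. There is $C$ with the following property. Let $N\ge C$, $B_{4L}(x)\subseteq B_N$ and $L^{-\beta}\le K\le1$. Suppose that $|F(D^2v,\cdot)-G(0)|\le K$ and $|v|\le KL^2$ in $B_{4L}(x)$. Put $K_s:=K(L/s)^{1-\nu'}$. Then, for each $s\in[1,L]$, there is an affine function $\ell$, which is zero if $s=L$, such that
\[
|(v-\ell)(y)-(v-\ell)(y')|\le CK_ss\,(|y-y'|+1)\qquad\text{for }y,y'\in\overline B_s(x).
\]
\end{lemma}

\begin{proof}
We claim that, for $y\in\overline B_L(x)$ and $1\le s\le3L$,
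\begin{equation}\label{e.camp}
\inf_{\ell\text{ affine}}\|v-\ell\|_{L^\infty(B_s(y))}\le CK_ss^2.
\end{equation}
Suppose that this holds at some scale $s\ge s_0$ with a large constant $C_1$; it does for $s=3L$. Let $v'$ solve $F(D^2v',\cdot)=G(0)$ in $B_s(y)$ with boundary values $v$. Then $|v-v'|\le Ks^2$. Apply Lemma~\ref{l.qual} to $v'$, with radius $s/2$ and with $8C_1K_s$ and $\max\{1,8C_1K_s\}$ in the roles of $K$ and $M$. Since $1-\nu'\ge\beta$, we have $K_s\ge cs^{-\beta}$. So $\eta\le C/C_1+Cs_0^{-\beta}$.

We obtain a solution of $G(D^2u)=G(0)$ in $B_{s/2}(y)$ which is close to $v'$. Its $C^{1,\nu}$ estimate gives, for $\sigma\le\frac14$,
\[
\inf_\ell\|v-\ell\|_{L^\infty(B_{\sigma s}(y))}\le C\big(\sigma^{1+\nu}+\omega(\eta)+C_1^{-1}\big)C_1K_ss^2.
\]
Choose $\sigma$ small, and then $C_1$ and $s_0$ large. The right side is then at most $\sigma^{1+\nu'}C_1K_ss^2=C_1K_{\sigma s}(\sigma s)^2$. Iteration proves \eqref{e.camp}.

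By \eqref{e.camp}, the slopes of the minimizing $\ell$ for the balls $B_{s'}(y)$ and $B_{2s'}(y)$ differ by at most $CK_{s'}s'=CKL(s'/L)^{\nu'}$. These bounds are summable over dyadic $s'\le s$. Hence, for $y\in\overline B_s(x)$ and $1\le s'\le2s$, all these slopes are within $CK_ss$ of the slope for $B_{3s}(x)$. The latter is at most $CKL$ when $s=L$. Applying \eqref{e.camp} with radius $\max\{1,|y-y'|\}$ completes the proof.
\end{proof}

\section{Decay of the correctors}\label{s.corr}

Fix $\nu\in(0,\frac12]$ and $C_\nu$. Let $\mathcal L$ be the class of laws which satisfy (P1)--(P3) with $K_0=1$, and whose effective operator has $C^{1,\nu}$ estimates with constant $C_\nu$. All constants below are uniform over $\mathcal L$. The class is preserved by the maps
\begin{equation}\label{e.inv}
F\mapsto a^{-1}F(A+a\,\cdot,\cdot)\ \ \text{with }a:=1+d\Lambda|A|,\qquad F\mapsto F(\cdot,h\,\cdot)\ \ \text{with }h\in\mathbb N.
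\end{equation}
The first map acts in the same way on $\overline F$, and the second leaves $\overline F$ unchanged.

From now on $G=\overline F$. If $\phi$ is the corrector for $A=0$ in $B_r(x)$, we put
\[
\X_r(x):=r^{-2}\|\phi\|_{L^\infty(B_r(x))},\qquad \X_r:=\X_r(0).
\]
Then $\X_r(x)\le1$, and $\X_r(x)$ is $\mathcal F(B_r(x))$-measurable. By comparison, the sup norm of a corrector in a ball is at most twice that of the corrector in any larger ball.

The goal of this section is the following estimate. Its condition on $\beta$ is equivalent to $(2-\nu)\theta<\frac12$.

\begin{proposition}\label{p.corr}
If $0<\beta<1/(3-2\nu)$, there is $C$ such that, for all $\P\in\mathcal L$ and $r,h\ge1$,
\[
\P\big[\X_r>(h/r)^\beta\big]\le C\exp(-h^d/C).
\]
\end{proposition}

\subsection{Preliminaries}

\begin{lemma}\label{l.union}
Let $h\ge1$ and $N\ge2$. Suppose that $\P[\X_r>(h/r)^\beta]\le p$ for all $r\ge h$ and all $\P\in\mathcal L$. Then, for some $C_*(d,\Lambda,\beta)$, the operator $F(\cdot,C_*h\,\cdot)$ satisfies $\mathrm H(\beta,N)$ on an event of probability at least $1-CN^Cp$.
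\end{lemma}

\begin{proof}
Each ball $B_r(x)\subseteq B_{C_*hN}$ with $r\ge h$ is contained in a ball of radius $2^jh\le Cr$ centered in $\lceil h\rceil\Z^d$. Changing $A$ by at most $c/N$ changes the corrector in $B_r(x)$ by at most $r^2/(2N)$. We can therefore restrict to $CN^C$ pairs consisting of a matrix and a ball. By (P2) and \eqref{e.inv}, the hypothesis applies to each pair. Outside an event of probability $CN^Cp$, all the correctors in question are then bounded by
\[
C(1+|A|)(h/r)^\beta r^2+r^2/(2N),
\]
with $C$ independent of $C_*$. For large $C_*$ and $r\le C_*hN$, this is at most $(1+|A|)(C_*h/r)^\beta r^2$.
\end{proof}

For $L\ge1$, let $w$ be the bounded solution of
\[
L^{-2}w+F(D^2w,\cdot)=\overline F(0)\quad\text{in }\R^d,
\]
and put $\Y:=L^{-2}w$, so that $|\Y|\le2$. To localize, we use
\[
\Gamma_r(y):=2e^{-r/(L\sqrt{d\Lambda})}\sum_{i=1}^d\cosh\frac{y_i}{L\sqrt\Lambda}.
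\]
It satisfies $L^{-2}\Gamma_r+\Pu^-(D^2\Gamma_r)=0$, it is at least $1$ outside $B_r$, and $\Gamma_r(0)\le Ce^{-cr/L}$.

Let $\phi$ be the corrector for $A=0$ in $B_r(x)$. Comparing $w$ with $\phi\pm(\|\phi\|_{L^\infty}+2L^2\Gamma_r(\cdot-x))$ gives
\begin{equation}\label{e.YX}
|\Y(x)|\le2(r/L)^2\X_r(x)+Ce^{-cr/L}.
\end{equation}
Conversely, the ABP inequality for $\phi-w$ gives
\begin{equation}\label{e.XY}
\X_r\le2(L/r)^2\sup_{B_r}|\Y|+C\Big(\fint_{B_r}|\Y|^d\Big)^{1/d}.
\end{equation}

We also use concentration in product spaces, in the following form due to Marton \cite{Ma}; see also \cite{Le}. Let $E_1,E_2$ be compact subsets of a product of $n$ Polish probability spaces. If each point of $E_1$ differs from each point of $E_2$ in at least $D$ coordinates, then
\begin{equation}\label{e.conc}
P(E_1)P(E_2)\le\exp(-D^2/n).
\end{equation}

\subsection{Improvement of the exponent}

\begin{lemma}\label{l.improve}
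Let $0<\beta<1/(3-2\nu)$ and $c_0>0$, and set
\[
\gamma:=\frac\beta{64}\Big(\frac12-(2-\nu)\theta\Big)>0.
\]
There are $L_0,c>0$ with the following property. If $L\ge L_0$, $\P\in\mathcal L$, and $\mathrm H(\beta,L^3)$ holds on an event $\mathcal G$ of probability at least $1-\exp(-L^{c_0})$, then
\[
\P\big[\X_L>L^{-\beta-\gamma}\big]\le\exp(-L^c).
\]
\end{lemma}

\begin{proof}
Choose $\nu'\in(0,\nu)$ so that $\vartheta:=(2-\nu')\theta$ satisfies $\frac\beta8(\frac12-\vartheta)\ge4\gamma$. Put
\begin{gather*}
\kappa:=\gamma/5,\qquad r:=L^{1+\kappa},\qquad s_1:=L^{1-\beta/8},\qquad s_2:=L^{1-\beta/2},\\
\Phi_s:=L^{-\beta+3\kappa}(L/s)^\vartheta,\qquad \delta:=L^{-\beta-2\gamma}.
\end{gather*}

\emph{Step 1.} We show that on $\mathcal G$, for each $x\in B_r$ and $s\in\{s_1,s_2\}$, there is a solution of $\overline F(D^2u)=\overline F(0)$ in $B_s(x)$ such that
\begin{equation}\label{e.approx}
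|w-u|\le\Phi_ss^2\quad\text{in }B_s(x).
\end{equation}
By \eqref{e.YX}, $|\Y|\le K:=L^{-\beta+2\kappa}$ in $B_{2L^2}$. So Lemma~\ref{l.reg} applies to $w$. By inf-convolution, there are an affine $\ell$ and a function $g$ with $\Lip g\le CK_ss$ such that $|w-\ell-g|\le CK_ss$ in $\overline B_s(x)$. Here $s^{-\beta}\le K_s\le L^{-\beta/4}$.

Let $u$ and $v$ solve $\overline F(D^2u)=\overline F(0)=F(D^2v,\cdot)$ in $B_s(x)$ with boundary values $\ell+g$. Then $|w-v|\le CK_ss+Ks^2$. By Proposition~\ref{p.dir}, $|u-v|\le Cs^\kappa(K_s/s)^\theta s^2$. Since
\[
K_s/s\le(K_s/s)^\theta=L^{-\beta+2\kappa\theta}(L/s)^\vartheta,
\]
we obtain \eqref{e.approx} for large $L$.

\emph{Step 2.} We estimate the effect of changing the environment in a few slabs. Consider the slabs $\{is_1\le x_1\le(i+1)s_1-1\}$ for $|i|\le2r/s_1$. Their number is $n\le CL^{\kappa+\beta/8}$, and they are separated by gaps of width one. We claim that, if $F,F'\in\mathcal G$ agree on all but at most $L^\kappa\sqrt n$ of these slabs, then
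\begin{equation}\label{e.lip}
|\Y(0)-\Y'(0)|\le\delta.
\end{equation}

Let $\mathcal I$ be the collection of closed intervals in the variable $x_1$ which correspond to the exceptional slabs and to the gaps. Put $s_I:=s_1$ for a slab and $s_I:=s_2$ for a gap. Let $\chi_I$ be a smooth nonnegative function which equals $1$ within distance $s_I$ of $I$ and has integral at most $Cs_I$. Let $\psi_I(x_1)$ be the convolution of $\chi_I$ with $\frac L{2\sqrt\Lambda}e^{-|\cdot|/(L\sqrt\Lambda)}$. Then
\[
L^{-2}\psi_I-\Lambda\psi_I''=\chi_I,\qquad 0\le\psi_I\le CLs_I.
\]
Define $\Psi:=C_1\sum_{I\in\mathcal I}\Phi_{s_I}\psi_I+4L^2\Gamma_r$. By the superadditivity of $\Pu^-$,
\begin{equation}\label{e.Psi}
L^{-2}\Psi+\Pu^-(D^2\Psi)\ge\frac{C_1}\Lambda\sum_{I\in\mathcal I}\Phi_{s_I}\chi_I.
\end{equation}
Also $\Psi(y)\le3\Psi(x)$ whenever $|x-y|\le L$.

Suppose that $w-w'-\Psi$ is positive somewhere. It is nonpositive outside $B_r$, so it has a positive global maximum at some $x\in B_r$. If $x_1$ belongs to no $I\in\mathcal I$, then $F=F'$ near $x$. In that case (F1) gives $L^{-2}(w-w')(x)+\Pu^-(D^2\Psi(x))\le0$, which contradicts \eqref{e.Psi}.

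So $x_1\in I$ for some $I$; write $s=s_I$. Since $\Psi(x)<(w-w')(x)\le2KL^2$ and $K\le\Phi_s$, \eqref{e.Psi} gives
\[
\Pu^-(D^2\Psi)\ge(C_1/\Lambda-6)\Phi_s\quad\text{in }B_s(x).
\]
Let $u,u'$ be given by Step 1 for $w,w'$. Then $\Pu^-(D^2(u-u'-\Psi))\le-(C_1/\Lambda-6)\Phi_s$ in $B_s(x)$. So the value of $u-u'-\Psi$ at $x$ is smaller than its maximum over the ball by at least $c(C_1/\Lambda-6)\Phi_ss^2$. By \eqref{e.approx}, this difference is at most $4\Phi_ss^2$. For large $C_1(d,\Lambda)$ we have a contradiction.

Hence $w-w'\le\Psi$. By symmetry,
\begin{align*}
|\Y(0)-\Y'(0)|&\le CL^{-1}\big(L^\kappa\sqrt n\,s_1\Phi_{s_1}+ns_2\Phi_{s_2}\big)+Ce^{-cL^\kappa}\\
&\le CL^{-\beta+5\kappa}\big(L^{-\frac\beta8(\frac12-\vartheta)}+L^{-\beta/8}\big)\le CL^{-\beta-3\gamma}.
\end{align*}
This proves \eqref{e.lip} for large $L$.

\emph{Step 3.} We show that $\Y$ concentrates. Let $m$ be a median of $\Y(0)$. The event $\mathcal G\cap\{\Y(0)\le m\}$ has probability at least $\frac14$. By Step 2, each of its elements differs from each element of $\mathcal G\cap\{\Y(0)>m+\delta\}$ on more than $L^\kappa\sqrt n$ slabs. By (P3), the restrictions of $F$ to the slabs are independent.

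Since $\Omega$ is a Borel subset of $C(\Sy\times\R^d)$, the two events can be approximated from within by compact sets. We apply \eqref{e.conc} to the images of these sets under restriction to the slabs. The lower tail is treated in the same way, and we obtain
\[
\P\big[|\Y(0)-m|>\delta\big]\le8\exp(-L^{2\kappa})+\exp(-L^{c_0}).
\]
By (P2), the same bound holds at each point of $\Z^d$. On $\mathcal G$, Lemma~\ref{l.reg} with $s=L$ shows that $\Y$ oscillates by at most $CK/L\le\delta$ on each unit cube meeting $B_{L^2}$. A union bound gives
\begin{equation}\label{e.flat}
\P\Big[\mathcal G\cap\Big\{\sup_{B_{L^2}}|\Y-m|\le2\delta\Big\}\Big]\ge1-\exp(-L^c).
\end{equation}

\emph{Step 4.} We estimate $m$. Take $F$ in the event in \eqref{e.flat}, and let $\phi$ be the corrector for $A=0$ in $B_{L^2}$. The function $w-\phi$ is bounded by $2L^2+L^{4-2\beta}$. It satisfies the two Pucci inequalities with right side $-\Y$. By (F2),
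\[
|m|\le2\delta+C(L^{-2}+L^{-2\beta})\le3\delta.
\]
So $|\Y|\le5\delta$ in $B_L$ on this event, and \eqref{e.XY} gives $\X_L\le C\delta\le L^{-\beta-\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.corr}]
\emph{Step 1.} We first obtain the exponent, with a weak tail. Call $\beta$ \emph{attained} if there are $C,c>0$ such that $\P[\X_r>r^{-\beta}]\le C\exp(-r^c)$ for all $r\ge1$ and $\P\in\mathcal L$. Theorem~\ref{t.AS}, with $U=B_1$, $g=0$ and $f=\overline F(0)$, shows that some $\beta>0$ is attained.

Suppose that $\beta<1/(3-2\nu)$ is attained, and let $\kappa>0$ be small. For large $r$, put $h:=\lceil r^\kappa\rceil$ and $L:=r/h$. By Lemma~\ref{l.union}, applied with $h/C_*$, the law of $F(\cdot,h\,\cdot)$ satisfies the hypothesis of Lemma~\ref{l.improve} for some $c_0>0$. The variable $\X_L$ for this operator equals $\X_r$ for $F$. Since $\kappa$ is arbitrary, every exponent below $\beta+\gamma$ is attained. As $\gamma$ is a positive continuous function of $\beta$ on $(0,1/(3-2\nu))$, every $\beta$ in this interval is attained.

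\emph{Step 2.} We improve the tail. Say that $(\beta,p)$ holds if
\[
\P\big[\X_r>(h/r)^\beta\big]\le C\exp(-h^p/C)\qquad\text{for all }r,h\ge1\text{ and }\P\in\mathcal L.
\]
By Step 1, for each $\beta<1/(3-2\nu)$ this holds for some $p>0$. We claim that $(\beta,p)$ implies $(\beta',\min\{d,p/\beta\})$ for every $\beta'\in(0,\beta)$. Since $\beta<\frac12$, the exponent $p$ at least doubles until it reaches $d$. Finitely many applications, with arbitrarily small losses in $\beta$, therefore prove the proposition.

Let $2\kappa:=\beta-\beta'$, and let $C_1$ be a large constant. We may assume that $C_1\le h\le r$. Put $\rho:=C_1r/h$ and $L:=\rho^{1-\kappa}$. Cover $B_r$ by $n\approx(h/C_1)^d$ cubes of side $\lceil\rho\rceil$, centered at points $x_j\in\lceil\rho\rceil\Z^d$. Set
\[
\xi_j:=\big(\rho^\beta\X_{C_2\rho}(x_j)\big)^d,
\]
where $C_2(d)$ is such that $B_{C_2\rho}(x_j)$ contains $B_\rho(x)$ for every $x$ in the $j$th cube. By \eqref{e.YX}, $|\Y|\le C\rho^{-\beta'}(1+\xi_j)^{1/d}$ on that cube. Since $(L/r)^2n^{1/d}\le C$, \eqref{e.XY} gives
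\begin{equation}\label{e.avg}
\X_r\le C\rho^{-\beta'}\Big(1+\frac1n\sum_j\xi_j\Big)^{1/d}.
\end{equation}

Let $q:=\min\{1,p/(\beta d)\}$. By $(\beta,p)$, we have $\mathbb E\exp(2c\xi_j^q)\le C$ for some $c>0$. With $\lambda:=cn^{q-1}$ we have $\lambda\min\{\xi_j,n\}\le c\xi_j^q$. Therefore
\[
\mathbb E\exp\big(\lambda\min\{\xi_j,n\}\big)\le1+\lambda\,\mathbb E\big[\xi_j\exp(c\xi_j^q)\big]\le1+C\lambda.
\]
By (P3), the $\xi_j$ split into $C(d)$ families of independent variables. We apply Chernoff's bound to each family, and use $\P[\max_j\xi_j>n]\le Cn\exp(-cn^q)$. This gives
\[
\P\Big[\sum_j\xi_j>Cn\Big]\le C\exp(-n^q/C).
\]
Outside this event, \eqref{e.avg} gives $\X_r\le CC_1^{-\beta'}(h/r)^{\beta'}\le(h/r)^{\beta'}$ for large $C_1$. Since $dq=\min\{d,p/\beta\}$, the claim follows.
\end{proof}

\section{The proof of Theorem~\ref{t.nu}}\label{s.proof}

\begin{proof}
After rescaling the space variable and the solutions, we may assume that $U\subseteq B_1$, $\P\in\mathcal L$, $\Lip g\le1$ and $\|f-\overline F(0)\|_{L^\infty}+\Lip f\le1$. Since $|u^\ep-u|\le C$, it suffices to treat $t\le t_0$ for a small constant $t_0$. We may also assume that
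\[
S:=t^{d/\alpha}\ep^{-d}\ge1.
\]

Choose $\beta<1/(3-2\nu)$ and $\kappa>0$ so that $\alpha_1:=\theta-\kappa>\alpha$. This is possible because $\theta\to1/(4-2\nu)$ as $\beta\to1/(3-2\nu)$. Let $C_1$ be the constant of Proposition~\ref{p.dir}, and define $r$ and $h$ by
\[
2C_1r^{-\alpha_1}=t,\qquad C_*h=(\ep r)^{-1}.
\]
Then $h^d=cSt^{-\kappa'}$, where $\kappa':=d/\alpha-d/\alpha_1>0$. For small $t_0$, both $r$ and $h$ are large.

By Proposition~\ref{p.corr} and Lemma~\ref{l.union}, the operator $F(\cdot,\cdot/(\ep r))$ satisfies $\mathrm H(\beta,r)$ outside an event of probability at most
\[
Cr^C\exp(-h^d/C)\le C\exp\big(C|\log t|-cSt^{-\kappa'}\big)\le C\exp(-S).
\]
The last inequality holds for small $t_0$, since $S\ge1$.

When $\mathrm H(\beta,r)$ holds, we apply Proposition~\ref{p.dir} with $K=1$ to the functions $r^2u(\cdot/r)$ and $r^2u^\ep(\cdot/r)$ in $rU$. This gives
\[
\sup_U|u^\ep-u|\le C_1r^{\kappa-\theta}=t/2,
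\]
and completes the proof.
\end{proof}

\section{Further remarks and open problems}\label{s.rem}

\subsection{Uniformity in the data}

The exceptional event in Section~\ref{s.proof} involves only the correctors. So the estimates of Theorems~\ref{t.main} and~\ref{t.nu} hold simultaneously for all $f$ and $g$ in bounded subsets of the Lipschitz spaces.

\subsection{The gap between $1/4$ and $1/3$}

Sections~\ref{s.mart} and~\ref{s.det} allow every $\theta<\frac13$ for every operator. The restriction $\theta<1/(4-2\nu)$ arises only in Lemma~\ref{l.improve}. There we bound the influence of a slab by the worst behavior of $w$ along it, and $w$ may imitate a singular solution of the effective equation. Singular solutions which are barely better than Lipschitz do exist in high dimensions \cite{NV}, so one cannot assume $\nu=\frac12$ in general. We have not been able to remove this loss. We also prove no lower bound on the error.

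\begin{question}
Does Proposition~\ref{p.corr} hold for every $\beta<\frac12$, with no regularity assumption on $\overline F$? By the argument of Section~\ref{s.proof}, this would give the estimate of Theorem~\ref{t.nu} for every $\alpha<\frac13$ and every law satisfying (P1)--(P3).
\end{question}

\end{document}
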